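\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Lat}{\mathbb{L}}
\newcommand{\Si}{\mathcal{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\eop}{\hfill$\Box$\medskip}
\newcommand{\rem}{\medskip\noindent{\bf Remark.} }

\title{Survival among Random Traps for Deterministic Motion:\\ An Application to the Periodic Lorentz Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We make each scatterer of a planar periodic Lorentz gas a trap, independently with probability $p$, and find the logarithmic asymptotics of the averaged survival probability, including the constant. For finite horizon we prove the Donsker--Varadhan law $\exp(-c\sqrt t)$, which Claus, Gaspard and van Beijeren expected for this model and tested numerically. If the corridors of the table span $r$ dimensions, the exponent after $n$ collisions is $c\sqrt n(\log n)^{r/4}$. We also find the asymptotic escape rate of a large finite sample, and we study survival in a fixed configuration of traps. The billiard results follow from a trapping theorem for regenerative processes which requires neither reversibility nor finite variance.
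\end{abstract}

\section{Introduction}

The theory of diffusion among random traps goes back to Balagurov and Vaks \cite{BV} and to Donsker and Varadhan \cite{DV1,DV2}. They found that the probability of avoiding all traps decays more slowly than any exponential, because the particle can hide in a large region which happens to be empty. Claus, Gaspard and van Beijeren \cite{CGB} raised the corresponding problem for Newtonian motion.

A particle travels at unit speed through a periodic array of convex scatterers, from which it reflects elastically. Each scatterer is a trap with probability $p$, and a collision with a trap removes the particle. How likely is the particle to be present at time $t$? Does this probability decay like $\exp(-c\sqrt t)$, with $c$ determined by the diffusion coefficient? At what rate do particles disappear from a large finite sample?

For tables with finite horizon, the authors of \cite{CGB} expected the stretched exponential law and observed it in simulations. The regime is hard to reach numerically, and their fitted asymptote differs from that of Donsker and Varadhan by about twenty percent. For a sample of side $N$ they argued heuristically that the escape rate is governed by the largest empty region, whose area is of order $\log N$. To our knowledge neither prediction has been proved, even up to constants.

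In general terms, one is given a process $Y_n$ on a discrete set of sites and a random function $\omega$ which equals $1$ at traps and $0$ elsewhere. If a visit to a trap is fatal with probability $\alpha$, the chance of surviving $n$ steps is
\begin{equation}\label{eq:S}
S_n(\omega)=E\prod_{i=0}^n\bigl(1-\alpha\,\omega(Y_i)\bigr).
\end{equation}
For fixed $\omega$ this is the {\em quenched} survival probability. Its average over $\omega$ is the {\em annealed} one.

For stochastic motion these quantities are well understood. The annealed asymptotics were obtained in \cite{DV1,DV2}, and extended to symmetric walks with matrix normalizations in \cite{SZ}. The quenched asymptotics are due to Sznitman \cite{Sz} for Brownian motion and to Antal \cite{An} for simple random walk; see also \cite{BK,Fu}. For processes with heavy-tailed jumps, the quenched and annealed exponents can have the same order \cite{KP}.

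For the Lorentz gas, the central limit theorem was proved in \cite{BS,BSC} for finite horizon. With infinite horizon it requires the normalization $\sqrt{n\log n}$ \cite{Bl,SV,CD}. P\`ene \cite{Pe} found the typical number of distinct scatterers visited, and large deviations of time averages were studied in \cite{RY,MN}. Escape through a small hole in a compact table was treated in \cite{DWY}.

None of these billiard results determines (\ref{eq:S}). The holes here are infinite in number and are not small. Survival is too rare to be seen by a limit theorem, and too likely to be seen by large deviations on the exponential scale. In this paper we determine its probability by an argument in three parts.
\begin{enumerate}
\item[(1)] We use the Young tower of the billiard to cut the sequence of scatterers into exactly independent blocks.
\item[(2)] We show that the process can linger in a large window only if the limiting density of traps vanishes on a large part of it. A compactness argument then bounds the probability of such a window.
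\item[(3)] We compare the best window available with an empty ellipse, in which the process is confined.
\end{enumerate}
Section~\ref{sec:abstract} carries out (2) and (3) for a general regenerative process. Section~\ref{sec:lorentz} carries out (1) and draws the conclusions for billiards.

Several ingredients have earlier sources. The regeneration in (1) is a version of constructions of Lalley \cite{La} and Korepanov \cite{Ko}. Making the traps periodic is a device from \cite{DV1,DV2}. Coarse graining the traps, and passing from rare windows to quenched bounds, are ideas from \cite{Sz,An,BK,Fu}. Rearrangement inequalities were applied to the Wiener sausage in \cite{PS}.

\subsection{Summary of Main Results}

Let $\rho$ be the number of scatterers per unit area and put $\beta=-\rho\log(1-p)$. Let $j_0$ be the first positive zero of the Bessel function $J_0$.
\begin{enumerate}
\item[(1)] Suppose the horizon is finite, and let $\mathcal D$ be the diffusion coefficient. The annealed survival probability at time $t$ is
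\[
\exp\Bigl(-(2j_0+o(1))\sqrt{\pi\beta\mathcal D\,t}\Bigr).
\]
The escape rate of an $N\times N$ sample is asymptotic in probability to $\pi j_0^2\beta\mathcal D/(2\log N)$.
\item[(2)] Suppose the corridors span $r\in\{1,2\}$ dimensions. The annealed probability of surviving $n$ collisions is $\exp(-(c+o(1))\sqrt n(\log n)^{r/4})$. The escape rate per collision is asymptotic to $c'(\log\log N)^{r/2}/\log N$. Both constants are explicit.
\item[(3)] Suppose $\alpha<1$. For finite horizon, the quenched exponent is asymptotic to $\pi j_0^2\beta\mathcal D\,t/(2\log t)$. For infinite horizon it has the same order as the annealed exponent.
\end{enumerate}
The precise statements are Theorems~\ref{thm:lorentz}, \ref{thm:time} and \ref{thm:corridor}.

\rem Items (1) and (2) hold for all $0<p<1$ and $0<\alpha\le1$, and so include the perfect traps of \cite{CGB}. For $\alpha=1$ we prove the quenched lower bound only for finite horizon and small $p$. We do not determine the quenched constant for infinite horizon.

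\section{A Regenerative Process with Random Traps}\label{sec:abstract}

\subsection{Setting and Assumptions}

\subsubsection{Sites and blocks}

Let $\Lat\subset\R^2$ be a lattice, and let $F$ be a half-open fundamental parallelogram centered at the origin. Let $\Si\supset\Lat$ be a discrete $\Lat$-invariant set of {\em sites}, with $\rho$ sites per unit area. We consider a process $(Y_n)_{n\ge0}$ in $\Si$ with $Y_0\in F$, and write $P$ and $E$ for its probability and expectation.

\medskip\noindent
(H1) There are random times $1\le t_0<t_1<\cdots$ with $Z_k:=Y_{t_k}\in\Lat$, such that the {\em blocks}
\[
b_k=(Y_{t_k+i}-Z_k)_{0\le i\le t_{k+1}-t_k},\qquad k\ge0,
\]
are i.i.d.\ and independent of the {\em initial segment} $(Y_0,\dots,Y_{t_0})$. Both $t_0$ and the duration $\ell=t_1-t_0$ of a block have a finite exponential moment.

\medskip
A block {\em visits} each of its points except the last. Let $X$ be its last point, let $\bar\ell=E\ell$, and let $W_k=Z_k-Z_0$. Thus $W$ is a random walk with step $X$. The process {\em restarted at} $z\in\Lat$ is the concatenation of the blocks, beginning at $z$.

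Fix $\sigma_1,\sigma_2>0$ and $e_1,e_2\in\{0,1\}$, and put $\Delta=\sigma_1\sigma_2$ and $r=e_1+e_2$. For $T\ge3$ define
\[
A_T=\mathrm{diag}\Bigl(\sigma_1\sqrt{T(\log T)^{e_1}},\ \sigma_2\sqrt{T(\log T)^{e_2}}\Bigr),\qquad
v(T)=\det A_T=\Delta\,T(\log T)^{r/2}.
\]
Let $D_a$ denote the closed disc of area $a$ centered at the origin.

\medskip\noindent
(H2) As $T\to\infty$, $A_T^{-1}W_{\lfloor T/\bar\ell\rfloor}$ converges in law to a standard Gaussian vector, and $T\,P(b_0\not\subset A_TD_a)\to0$ for every $a>0$.

\medskip\noindent
(H3) For every subgroup $\Gamma\subset\Lat$ of finite index, $Y$ almost surely visits each class of $\Si/\Gamma$ infinitely often.

\subsubsection{Introduction of traps}

Fix $0<p<1$ and $0<\alpha\le1$. The variables $\omega(y)$, $y\in\Si$, are independent of one another and of $Y$, and equal $1$ with probability $p$ and $0$ otherwise. We use $\PP$ and $\EE$ for their law. A set is {\em empty} if it contains no trap. Put
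\[
\beta=-\rho\log(1-p),\qquad \Lambda=\pi j_0^2/2 .
\]
Then $A_TD_a$ is empty with probability $e^{-(\beta a+o(1))v(T)}$. The first Dirichlet eigenvalue of $-\frac12\nabla^2$ on $D_a$ is $\Lambda/a$.

Define $S_n(\omega)$ by (\ref{eq:S}), and define $S_n^z(\omega)$ in the same way for the process $z+Y$, $z\in\Lat$. To model a finite sample with periodic boundary conditions, restrict $\omega$ to $NF$ and extend it $N\Lat$-periodically. Call the result $\omega^N$. The upper and lower {\em escape rates} $\gamma_N^+$ and $\gamma_N^-$ are the upper and lower limits, as $n\to\infty$, of
\[
-\frac1n\log\Bigl(N^{-2}\sum_{z\in\Lat/N\Lat}S_n^z(\omega^N)\Bigr).
\]

\subsubsection{Statement of results}

\begin{theorem}\label{thm:abstract}
Assume (H1)--(H3).
\begin{enumerate}
\item[(a)] As $n\to\infty$,
\[
\log\EE S_n\sim-j_0\sqrt{2\pi\beta\Delta\,n}\;\bigl(\tfrac12\log n\bigr)^{r/4}.
\]
\item[(b)] As $N\to\infty$,
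\[
\frac{\log N}{(\log\log N)^{r/2}}\,\gamma_N^\pm\longrightarrow\frac{\pi j_0^2}{4}\beta\Delta\qquad\mbox{in probability.}
\]
\item[(c)] Suppose that $r=0$ and that $Y$ has bounded increments. Then almost surely
\[
\limsup_{n\to\infty}\frac{\log n}{n}\log S_n(\omega)\le-\frac{\pi j_0^2}{4}\beta\Delta .
\]
If $\alpha<1$, the limit exists and equality holds almost surely. If $\alpha=1$ and $p$ is small enough, the same is true with positive probability.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{thm:abstract}}

The argument is arranged as follows:
\begin{enumerate}
\item obtain a local limit theorem for the walk $W$;
\item bound from below the probability of staying in an ellipse;
\item bound survival in a window in terms of the limiting density of traps;
\item show that windows which allow long survival are rare;
\item choose the scale $T$ for each of (a), (b) and (c).
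\end{enumerate}
The letters $c$ and $C$ denote positive constants which do not depend on $T$, $n$, $N$ or $\omega$.

\subsubsection{The embedded walk}

Let $\Gamma$ be the group generated by the differences of possible values of $X$. If $\Gamma$ had rank at most one, each $W_k$ would be supported on a line, contrary to (H2). So $\Gamma$ has finite index $d$ in $\Lat$.

We replace $t_k$ by $t_{dk}$, which preserves (H1)--(H3). Now $X\in\Gamma$, and the differences of its possible values still generate $\Gamma$. Let $G\ni0$ be a fundamental parallelogram of $\Gamma$, with area $|G|$.

Every class of $\Si/\Gamma$ is visited by $b_0$ with positive probability. Indeed $Z_k\in Z_0+\Gamma$ for all $k$, so otherwise the translate of this class by $Z_0$ would never be visited after time $t_0$, contrary to (H3). Hence there are $q>0$ and a set $\mathcal Y$ of representatives of the $\rho|G|$ classes such that
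\begin{equation}\label{eq:visit}
P(b_0\mbox{ visits }y)\ge q\qquad\mbox{for each }y\in\mathcal Y .
\end{equation}

Write $M=T/\bar\ell$. Let $B$ be a standard planar Brownian motion, and let $p_h$ be the density of $B_h$. By (H2) and Skorokhod's invariance principle for triangular arrays \cite[Theorem 16.14]{Ka},
\begin{equation}\label{eq:wip}
\bigl(A_T^{-1}W_{\lfloor sM\rfloor}\bigr)_{s\ge0}\Longrightarrow B .
\end{equation}

\begin{lemma}\label{lem:llt}
If $T\to\infty$ and $k/M\to h>0$, then
\[
\sup_{z\in\Gamma}\Bigl|\frac{v(T)}{|G|}P(W_k=z)-p_h(A_T^{-1}z)\Bigr|\to0 .
\]
\end{lemma}

\pf Let $\phi$ be the characteristic function of $X$. Apply Fourier inversion on $\Gamma$ and substitute $u=A_T^{-1}\theta$. By (\ref{eq:wip}), $\phi(A_T^{-1}\theta)^k\to e^{-h|\theta|^2/2}$ locally uniformly, so only the tails of the integral need attention.

Outside any fixed neighborhood of $0$ in the dual torus we have $|\phi|\le1-c$, by the definition of $\Gamma$. That region contributes $O(v(T)(1-c)^k)=o(1)$.

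The locally uniform convergence also gives $T_0$ such that $1-|\phi(u)|\ge c/T'$ whenever $T'\ge T_0$ and $|A_{T'}u|=1$. Suppose $|A_{T_0}u|\le1\le|A_Tu|$, and choose $T'\in[T_0,T]$ with $|A_{T'}u|=1$. The entries of $A_T/T$ decrease with $T$, so $|\theta|=|A_Tu|\le T/T'$. Therefore $|\phi(u)|^k\le e^{-ck/T'}\le e^{-c'|\theta|}$, and dominated convergence applies. \eop

\subsubsection{Confinement in an ellipse}

\begin{lemma}\label{lem:confine}
Given $a,\eta>0$, there is $c>0$ such that for all large $T$, all $n$ and all $z\in\Lat\cap A_TD_{a/4}$, the process restarted at $z$ stays in $A_TD_a$ for $n$ steps with probability at least $c\exp(-(\Lambda/a+\eta)n/T)$.
\end{lemma}

\pf Start a Brownian motion at $x\in D_{a/4}$, and let $s\ge2$. With probability at least $c_0e^{-\Lambda s/a}$ it stays in the interior of $D_a$ until time $s$ and ends in the interior of $D_{a/4}$. Here $c_0$ is independent of $x$ and $s$, by the eigenfunction expansion.

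Fix $s$, and consider the event that the next $\lfloor sM\rfloor$ blocks lie in $A_TD_a$, end in $A_TD_{a/4}$, and last at least $(s-1)T$ steps. By (\ref{eq:wip}), the second part of (H2) and the law of large numbers, its probability is at least $\frac12c_0e^{-\Lambda s/a}$ for large $T$. This is uniform in $z$, as one sees by passing to subsequences along which $A_T^{-1}z$ converges.

Repeat the event $\lceil n/((s-1)T)\rceil$ times. The lemma follows if $s$ is so large that $(\Lambda s/a+\log(2/c_0))/(s-1)\le\Lambda/a+\eta$. \eop

\subsubsection{Limiting density of traps in a window}

For $z\in\Gamma$ put $\xi(z)=\max_{y\in\mathcal Y}\omega(z+y)$. The sets $z+\mathcal Y$ are disjoint, so these variables are independent, with $\PP(\xi(z)=0)=e^{-\beta|G|}$.

Fix $s>0$ and a closed square $Q$ centered at the origin. The {\em profile} of $\omega$ is the function $V_T^\omega$ on $Q$ which equals $\xi(z)$ when $A_Tx\in z+G$. It belongs to the set $\mathcal V$ of measurable functions $Q\to[0,1]$, which is compact and metrizable in the weak-$*$ topology of $L^\infty(Q)$. For $V\in\mathcal V$, let $a(V)$ be the area of $\{V=0\}$.

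Erase all traps outside the {\em window} $A_T(2Q)$. Let $u_T(\omega)$ be the probability that the process restarted at $0$ then survives its first $\lfloor sM\rfloor$ blocks. Erasing can only increase survival, and for large $T$ it does not change the profile.

\begin{lemma}\label{lem:usc}
If $T_j\to\infty$ and $V_{T_j}^{\omega_j}\to V$ in $\mathcal V$, then
\[
\limsup_j u_{T_j}(\omega_j)\le P(B\mbox{ reaches }\partial Q\mbox{ by time }s)+P(B\mbox{ stays in }D_{a(V)}\mbox{ until time }s).
\]
\end{lemma}

\pf We drop the index $j$. Fix $m\ge2$, and put $h=s/m$ and $k_i=\lfloor ihM\rfloor$. Let $g(z,b)$ be the product of $1-\alpha\omega(z+y)$ over the visits $y$ of the block $b$. By (\ref{eq:visit}),
\begin{equation}\label{eq:kill}
E\,g(z,b_0)\le1-\alpha q\,\xi(z)\qquad\mbox{for }z\in\Gamma\cap A_TQ .
\end{equation}
If we ignore absorption except during the blocks $b_{k_1},\dots,b_{k_{m-1}}$, we get
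\[
u_T\le P(W_{k_i}\notin A_TQ\mbox{ for some }i<m)+E\prod_{i=1}^{m-1}1_{A_TQ}(W_{k_i})\,g(W_{k_i},b_{k_i}).
\]
By (\ref{eq:wip}), the upper limit of the first term is at most the first probability in the lemma.

In the second term, restrict each $b_{k_i}$ to a finite set of blocks of probability at least $1-\delta$. This costs at most $m\delta$. What remains is the sum, over $z_i\in\Gamma\cap A_TQ$ and blocks $b^i$ in the finite set, of
\[
\prod_{i=1}^{m-1}P(b_0=b^i)\,g(z_i,b^i)\,P\bigl(W_{n_i}=z_i-z_{i-1}-X(b^{i-1})\bigr).
\]
Here $z_0=X(b^0)=0$, $n_1=k_1$, and $n_i=k_i-k_{i-1}-1$ for $i\ge2$. By Lemma~\ref{lem:llt}, the last factor is
\[
\frac{|G|}{v(T)}\Bigl(p_h\bigl(A_T^{-1}(z_i-z_{i-1})\bigr)+o(1)\Bigr)
\]
uniformly. There are $O(v(T)^{m-1})$ choices of the $z_i$, so the errors add up to $o(1)$. The main term no longer couples different blocks, and we may sum over each $b^i$ using (\ref{eq:kill}). With $x_0=0$, the result is at most
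\[
\int_{Q^{m-1}}\prod_{i=1}^{m-1}p_h(x_i-x_{i-1})\bigl(1-\alpha qV_T^\omega(x_i)\bigr)\,dx+o(1).
\]
Products of bounded weak-$*$ convergent functions of separate variables converge weak-$*$. So the integral tends to $E\prod_{i<m}f(B_{ih})$, where $f=(1-\alpha qV)1_Q$. We now let $\delta\to0$.

The Brascamp--Lieb--Luttinger inequality \cite{BLL} says that the integral of a product of nonnegative functions of linear combinations of the $x_i$ does not decrease when each function is replaced by its symmetric decreasing rearrangement. Since $p_h^*=p_h$, it gives
\[
E\prod_{i=1}^{m-1}f(B_{ih})\le E\prod_{i=1}^{m-1}f^*(B_{ih}).
\]
The set $\{f=1\}$ has area $a(V)$. Thus $f^*\le1$ everywhere and $f^*<1$ outside $D_{a(V)}$. A continuous path which leaves this closed disc by time $s$ spends an interval of time where $f^*$ is bounded away from $1$. Along such a path the product tends to $0$ as $m\to\infty$. Bounded convergence completes the proof. \eop

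\subsubsection{Windows which allow long survival}

\begin{lemma}\label{lem:window}
Given $a,\eta>0$, one can choose $s$ and $Q$ so that for all large $T$,
\[
\PP\bigl(u_T(\omega)>e^{-(\Lambda/a-\eta)s}\bigr)\le e^{-(\beta a-\eta)v(T)} .
\]
\end{lemma}

\pf Brownian motion stays in $D_a$ until time $s$ with probability at most $Ce^{-\Lambda s/a}$. Choose $s$ so that this is less than $\frac12e^{-(\Lambda/a-\eta)s}$. Then choose $Q$ so that the probability of reaching $\partial Q$ by time $s$ obeys the same bound.

Call $\omega$ {\em bad} at scale $T$ if $u_T(\omega)>e^{-(\Lambda/a-\eta)s}$. Let $\mathcal K_{T_0}$ be the closure in $\mathcal V$ of the profiles of bad configurations at scales $T\ge T_0$, and let $\mathcal K=\bigcap_{T_0}\mathcal K_{T_0}$. By Lemma~\ref{lem:usc}, every $V\in\mathcal K$ has $a(V)>a$.

Next let $U\subset Q$ be measurable with $|U|\ge a$, and put $w_z=|A_TU\cap(z+G)|/|G|\in[0,1]$. Then
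\[
\sum_zw_z=\frac{v(T)}{|G|}|U|,\qquad\sum_zw_z\xi(z)=\frac{v(T)}{|G|}\int_UV_T^\omega .
\]
Jensen's inequality gives $\EE e^{-\lambda w_z\xi(z)}\le(e^{-\beta|G|}+e^{-\lambda})^{w_z}$ for $\lambda>0$. Taking $\lambda$ large and then $\delta$ small, we obtain from Markov's inequality that
\begin{equation}\label{eq:chernoff}
\PP\Bigl(\int_UV_T^\omega<\delta\Bigr)\le\exp\Bigl(\frac{v(T)}{|G|}\bigl[\lambda\delta+a\log(e^{-\beta|G|}+e^{-\lambda})\bigr]\Bigr)\le e^{-(\beta a-\eta/2)v(T)} .
\end{equation}

For $V\in\mathcal K$, the set $\{V'\in\mathcal V:\int_{\{V=0\}}V'<\delta\}$ is an open neighborhood of $V$. Finitely many of these sets cover $\mathcal K$. By compactness they also cover $\mathcal K_{T_0}$ for some $T_0$. Summing (\ref{eq:chernoff}) over this finite cover proves the lemma. \eop

All three upper bounds on survival come from the following statement.

\begin{proposition}\label{prop:upper}
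Given $a,\eta>0$, there is $C$ such that the following holds for all large $T$ and all integers $N\ge T$. Outside an event of $\PP$-probability at most $N^2e^{-(\beta a-\eta)v(T)}$,
\[
S_n^z(\omega^N)\le C\exp\bigl(-(\Lambda/a-\eta)\,n/T\bigr)\qquad\mbox{for all }z\in\Lat\mbox{ and }n\ge0 .
\]
\end{proposition}

\pf We may assume $\eta<\Lambda/a$. Apply Lemma~\ref{lem:window} with $\eta/2$. A window has diameter $o(T)$, so its sites are distinct modulo $N\Lat$. Hence each of the $N^2$ translates of $\omega^N$ by $\Lat$ has the same law in the window as $\omega$. Outside an event of the stated probability, none of these translates is bad.

In that case, whatever the past, each successive group of $\lfloor sM\rfloor$ blocks is survived with probability at most $e^{-(\Lambda/a-\eta/2)s}$. Fix $\delta>0$ and put $k=\lfloor(1-\delta)n/\bar\ell\rfloor$. By (H1) and the exponential Chebyshev inequality, $P(t_k>n)\le Ce^{-cn}$. The first $k$ blocks contain at least $(1-\delta)n/(sT)-2$ complete groups. Therefore
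\[
S_n^z(\omega^N)\le C\exp\bigl(-(\Lambda/a-\eta/2)(1-\delta)\,n/T\bigr)+Ce^{-cn}.
\]
Take $\delta$ small, and then $T$ so large that $c\ge\Lambda/(aT)$. \eop

\subsubsection{The annealed law}

Define $T$ by $Tv(T)=n$, and write $v=v(T)=n/T$. Then $\log T\sim\frac12\log n$, and so
\begin{equation}\label{eq:v}
v\sim\sqrt{\Delta n}\,\bigl(\tfrac12\log n\bigr)^{r/4}.
\end{equation}
Part (a) is thus the assertion that $\log\EE S_n\sim-2\sqrt{\beta\Lambda}\,v$.

Fix an initial segment of positive probability. For large $T$ it lies in $A_TD_{a/4}$. Requiring $A_TD_a$ to be empty and applying Lemma~\ref{lem:confine}, we get
\[
\EE S_n\ge\exp\bigl(-(\beta a+\Lambda/a+\eta+o(1))v\bigr).
\]
The choice $a=\sqrt{\Lambda/\beta}$ gives the lower bound.

For the upper bound put $N=\lceil T\rceil$. A site visited $k$ times contributes the factor $H(k)=\EE(1-\alpha\omega(y))^k$ to the average of the product in (\ref{eq:S}). Two decreasing functions of $\omega(y)$ are positively correlated, so $H(k+k')\ge H(k)H(k')$. Identifying sites modulo $N\Lat$ therefore increases the average:
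\[
\EE S_n(\omega)\le\EE S_n(\omega^N).
\]

Fix $\delta>0$. Let $a_j=j\delta$ for $0\le j\le J$, where $\beta a_J\ge2\sqrt{\beta\Lambda}$. For $j\ge1$, let $\mathcal E_j$ be the exceptional event of Proposition~\ref{prop:upper} with $a=a_j$ and $\eta=\delta$. Let $\mathcal E_0$ be the whole space. Decomposing according to the first $j$ for which $\mathcal E_j$ fails, we find
\[
\EE S_n(\omega^N)\le\PP(\mathcal E_J)+C\sum_{j=1}^J\PP(\mathcal E_{j-1})\,e^{-(\Lambda/a_j-\delta)v}
\le C'N^2e^{-(2\sqrt{\beta\Lambda}-(\beta+2)\delta)v},
\]
because $\beta a_j+\Lambda/a_j\ge2\sqrt{\beta\Lambda}$. Since $\log N=o(v)$ and $\delta$ is arbitrary, (a) follows.

\subsubsection{Finite samples}

Define $T$ by $v(T)=\log N$, so that $1/T\sim\Delta(\log\log N)^{r/2}/\log N$.

If $a>2/\beta$ and $\eta$ is small, the exceptional probability in Proposition~\ref{prop:upper} tends to zero. Outside the exceptional event, $\gamma_N^-\ge(\Lambda/a-\eta)/T$.

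Now let $a<2/\beta$. The set $NF$ contains $N^{2-o(1)}$ disjoint ellipses $z+A_TD_a$ with $z\in\Lat$. They are empty independently, each with probability $N^{-\beta a+o(1)}$. So one of them is empty with probability tending to one. Apply Lemma~\ref{lem:confine} to the process $z+Y$ after a fixed initial segment. This gives $\gamma_N^+\le(\Lambda/a+\eta)/T$.

Letting $a\to2/\beta$ and $\eta\to0$ proves (b).

\subsubsection{The quenched law}

{\bf Upper bound.} For $2^j\le n<2^{j+1}$, take $v(T)=\log2^j$ and $N=K2^j$. Since the increments are bounded, we can fix the integer $K$ so that $Y_0,\dots,Y_n\in NF$. Then $S_n(\omega)=S_n(\omega^N)$.

If $\beta a-\eta>2$, the exceptional probabilities in Proposition~\ref{prop:upper} are summable in $j$. As $T\sim\Delta^{-1}\log n$, the Borel--Cantelli lemma gives the upper bound in (c).

\medskip\noindent
{\bf Lower bound.} Take $v(T)=\log n$. For small $\delta>0$ put $R=n^{1-\delta}$ and $a=(2-3\delta)/\beta$. We show that for large $n$ there is an empty ellipse $z+A_TD_a$ whose center the process reaches, unabsorbed and at a regeneration time, with probability at least $\exp(-n^{1-\delta/2})$. Since $n^{1-\delta/2}=o(n/\log n)$, Lemma~\ref{lem:confine} then finishes the proof.

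Here $X$ is integrable, and $EX=0$ by (H2). Its possible values are not contained in a line, so they generate $\R^2$ as a convex cone. For each possible value $x$, some negative integer multiple of $x$ is therefore a sum of possible values, and hence so is $-x$. Thus the possible values generate $\Gamma$ as a semigroup.

Fix an initial segment of positive probability, ending at $z_0$, and identify $z_0+\Gamma$ with the square grid. For each of the four unit steps, fix a string of blocks of positive probability with that displacement. The process follows a prescribed grid path of $m$ steps, using these strings, with probability at least $e^{-Cm}$ and in time at most $Cm$.

Suppose $\alpha<1$. Such a journey is survived with probability at least $(1-\alpha)^{Cm}$. There are $n^{2-2\delta-o(1)}$ disjoint ellipses centered at grid points within distance $R$ of $z_0$. Each is empty with probability $n^{-2+3\delta+o(1)}$. The probability that none is empty is at most $\exp(-n^{\delta-o(1)})$, which is summable. This proves the claim when $\alpha<1$.

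Suppose $\alpha=1$. Call a grid point {\em open} if the four strings started there meet no trap, and {\em closed} otherwise. This is a finite range percolation, and a point is closed with probability at most $Cp$. Allow diagonal steps in closed paths. For small $p$, a given point starts a self-avoiding closed path of $m$ points with probability at most $8^m(Cp)^{cm}\le100^{-m}$. Planar duality (see \cite{Gr}) now has two consequences.

First, with probability at least $\frac12$, the initial segment meets no trap and $z_0$ starts an infinite open path. We work on this event.

Second, let $L=\lceil(\log n)^2\rceil$, and divide a grid square of side about $R$ centered at $z_0$ into horizontal strips of width $L$, and also into vertical ones. Almost surely for large $n$, every strip is crossed lengthwise by a self-avoiding open path. Each crossing has $O(RL)$ points, and each horizontal crossing meets each vertical one. Moreover, any open path in the square with diameter at least $4L$ meets a crossing.

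Place $n^{2-2\delta-o(1)}$ boxes of radius $4L$ in the square, at mutual distance at least $L$. For each box, consider the event that the ellipse about its center is empty and that the center is joined to the boundary of the box by an open path. Both conditions are decreasing in $\omega$. By Harris's inequality the event has probability at least $\frac12n^{-2+3\delta+o(1)}$. Different boxes are independent, so almost surely the event occurs for some box when $n$ is large. Its center is then joined to $z_0$ by an open path of length $O(RL)=o(n^{1-\delta/2})$. This proves the claim when $\alpha=1$, and with it Theorem~\ref{thm:abstract}. \eop

\section{The Lorentz Gas with Traps: An Application}\label{sec:lorentz}

\subsection{Setting and Statement of Results}

\subsubsection{Properties of the billiard}

The scatterers are disjoint compact convex sets with $C^3$ boundaries of positive curvature. They form finitely many orbits under a lattice $\Lat$. Choose a reference point in each scatterer, in an $\Lat$-invariant way, and let $\Si$ be the set of these points. The origin is the reference point of the scatterer carrying the base of the tower in (B2) below.

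The particle starts on a scatterer whose reference point is in $F$, distributed according to the invariant measure $\cos\varphi\,dr\,d\varphi$ of the collision map, normalized. Let $Y_n$ be the reference point of the $n$th scatterer hit. Define $\kappa\in\Lat$ by $Y_1\in\kappa+F$. Invariance of the measure implies that $(Y_{n+1}-\kappa)_{n\ge0}$ has the same law as $Y$.

A {\em corridor} is an infinite open strip which meets no scatterer. Let $r$ be the dimension of the span of the directions of the corridors. The horizon is finite exactly when $r=0$. We use the following published facts.

\medskip\noindent
(B1) {\em Ergodicity} \cite{Si,CM}. The collision map on $\R^2/\Gamma$ is ergodic for every subgroup $\Gamma\subset\Lat$ of finite index.

\medskip\noindent
(B2) {\em The tower} \cite{Yo,Ch,SV}; see \cite[Section 2]{MPT} for a summary. There are a countable alphabet $\mathcal A$ and a shift invariant probability $m$ on $\mathcal A^{\mathbb N}$. Each $a\in\mathcal A$ carries a path in $\Si$ from $0$ to a point of $\Lat$, with $R(a)\ge1$ steps and total length $\psi(a)$. They have these properties.
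\begin{enumerate}
\item[(i)] The measure $U\mapsto m(aU)$ has a positive density $J_a$ with respect to $m$. The functions $\log J_a$ have a common Lipschitz constant $C_0$ for the metric $\theta^{s(x,x')}$. Here $0<\theta<1$, and $s(x,x')$ is the number of initial symbols shared by $x$ and $x'$.
\item[(ii)] $m(R>x)\le Ce^{-cx}$ and $m(\psi>x)\le Cx^{-2}$.
\item[(iii)] The law of $Y$ is obtained as follows. Choose a pair $(a_0,l)$, with $0\le l<R(a_0)$, with probability proportional to $m(a_0)$. Choose $a_1a_2\ldots$ according to $m(\,\cdot\,|a_0)$. Concatenate the paths of $a_0,a_1,\dots$, delete the first $l$ steps, and translate by $\Lat$ so that the path begins in $F$.
\end{enumerate}
The symbols are the branches of the quotient return map of Young's tower. The path of a symbol is well defined because the points of one branch are not separated by a singularity before they return.

\medskip\noindent
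(B3) {\em Central limit theorem.} If $r=0$, then $Y_n/\sqrt n$ converges in law to a nondegenerate centered Gaussian vector \cite{BS,BSC}. If $r\ge1$, the projection of $Y_n/\sqrt{n\log n}$ to the span of the corridor directions converges to a nondegenerate centered Gaussian vector in that span \cite{SV,CD}; see also \cite{MPT}.

\medskip\noindent
(B4) {\em Long flights} \cite{Bl,SV,CM}. If $r\ge1$, then $\kappa$ lies within a bounded distance of the span of the corridor directions, and $P(|\kappa|>x)\le Cx^{-2}$. There are $y_0,y_1\in\Lat$ with $y_1\ne0$ such that $P(\kappa=y_0+ky_1)\ge ck^{-3}$ for all large $k$.

\medskip\noindent
(B5) {\em Large deviations} \cite{RY,MN}. Let $r=0$ and $\delta>0$. The time average of a Lipschitz function over $n$ collisions differs from its mean by more than $\delta$ with probability at most $Ce^{-cn}$.

\medskip
If $r=0$ or $r=2$, choose Cartesian axes which diagonalize the covariance in (B3), and put $e_1=e_2=r/2$. If $r=1$, take the first axis along the corridors, and put $e_1=1$ and $e_2=0$.

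\subsubsection{Statement of Results}

\begin{theorem}\label{thm:lorentz}
For every table as above, there are $\sigma_1,\sigma_2>0$ such that $A_n^{-1}Y_n$ converges in law to a standard Gaussian vector. With $\Delta=\sigma_1\sigma_2$, conclusions (a) and (b) of Theorem~\ref{thm:abstract} hold for all $0<p<1$ and $0<\alpha\le1$. If the horizon is finite, conclusion (c) holds as well.
\end{theorem}

\rem Substituting the covariance of the limit law at time $n$ into the classical formula would give $(\log n)^{r/4}$ in (a). The correct factor is $(\frac12\log n)^{r/4}$. The reason is that a surviving particle crosses its ellipse in $n^{1/2+o(1)}$ steps, and the logarithm in the variance must be evaluated on that time scale.

\medskip
For finite horizon, let $\bar\tau$ be the mean free flight, and let $\mathcal D=\Delta/(2\bar\tau)$. This is the geometric mean of the eigenvalues of the diffusion tensor. Define $S(t,\omega)$ by taking the product in (\ref{eq:S}) over the collisions up to time $t$. Let $\tilde\gamma_N^\pm$ be the corresponding escape rates per unit time.

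\begin{theorem}\label{thm:time}
If the horizon is finite, then
\[
\log\EE S(t)\sim-2j_0\sqrt{\pi\beta\mathcal D\,t},\qquad
\tilde\gamma_N^\pm\log N\to\frac{\pi j_0^2}{2}\beta\mathcal D\quad\mbox{in probability.}
\]
Moreover,
\[
\log S(t,\omega)\sim-\frac{\pi j_0^2}{2}\beta\mathcal D\,\frac{t}{\log t}
\]
almost surely if $\alpha<1$, and with positive probability if $\alpha=1$ and $p$ is small.
\end{theorem}

For infinite horizon it is necessary to count collisions. In continuous time a single long flight already gives $\EE S(t)\ge ct^{-2}$. Long flights also change the quenched behavior.

\begin{theorem}\label{thm:corridor}
If $r\ge1$ and $\alpha<1$, there is $C<\infty$ such that almost surely
\[
1\le\liminf_{n\to\infty}\frac{\log S_n(\omega)}{\log\EE S_n}\le\limsup_{n\to\infty}\frac{\log S_n(\omega)}{\log\EE S_n}\le C .
\]
\end{theorem}

\subsection{Proof of Theorem \ref{thm:lorentz}}

Assumption (H3) is immediate from (B1). It remains to
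\begin{enumerate}
\item construct the regeneration times of (H1) from the tower;
\item transfer the central limit theorem from $Y$ to $W$;
\item find the limit in the missing direction when $r=1$.
\end{enumerate}

\subsubsection{Building the blocks}

\begin{lemma}\label{lem:regen}
On an enlarged probability space, $Y$ satisfies (H1). The total length $\Psi$ of a block satisfies $P(\Psi>x)\le Cx^{-2}$.
\end{lemma}

\pf Put $K=(C_0+1)/(1-\theta)$ and $\epsilon=e^{-K}/K$. Call a probability density $g$ on $(\mathcal A^{\mathbb N},m)$ {\em regular} if $\log g$ is $K$-Lipschitz. The space has diameter at most one, so a regular density satisfies $e^{-K}\le g\le e^K$.

Suppose a sequence has regular density $g$. Given that its first symbol is $a$, the rest has density $g_a(x)$ proportional to $J_a(x)g(ax)$. The Lipschitz constant of $\log g_a$ is at most $C_0+\theta K=K-1$. Write
\begin{equation}\label{eq:split}
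g_a=\epsilon\cdot1+(1-\epsilon)\tilde g_a .
\end{equation}
On $u\ge-K$, the derivative of $\log(e^u-\epsilon)$ is at most $K/(K-1)$. Hence $\tilde g_a$ is regular.

We generate the symbols one at a time, keeping track of a regular density $g$. Draw a symbol $a$ with its probability under $g\,dm$. Then toss a fresh coin which shows heads with probability $\epsilon$. Replace $g$ by $1$ on heads, and by $\tilde g_a$ on tails. By (\ref{eq:split}) and induction on the length of a word, the resulting sequence has law $g\,dm$ for the initial $g$.

To produce $Y$, draw $(a_0,l)$ as in (B2)(iii). The remaining sequence has density $g_{a_0}$ with $g=1$, so we toss the first coin and continue as above. Let $t_0<t_1<\cdots$ be the times at which the paths of the symbols followed by heads end. After each head the procedure starts afresh from the density $1$. The blocks are therefore i.i.d.\ and independent of the initial segment.

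Given the past, each symbol $a$ after the first has probability at most $e^Km(a)$. So the conditional expectation of $e^{\lambda R}$ is at most
\[
C_\lambda=1+e^K\sum_am(a)\bigl(e^{\lambda R(a)}-1\bigr),
\]
which tends to $1$ as $\lambda\to0$. Hence $Ee^{\lambda\ell}\le\sum_k\epsilon(1-\epsilon)^{k-1}C_\lambda^k<\infty$ for small $\lambda>0$. The same argument applies to $t_0$, since $R(a_0)$ has an exponential moment.

Finally, if a block has $k$ symbols and $\Psi>x$, one of them has $\psi>x/k$. Therefore
\[
P(\Psi>x)\le\sum_{k\ge1}(1-\epsilon)^{k-1}\,k\,e^K\,m(\psi>x/k)\le Cx^{-2}.
\]
\eop

\subsubsection{The limit law of the embedded walk}

Put $d_i(T)=\sqrt{T(\log T)^{e_i}}$. If $e_i=0$, the $i$th coordinate of $Y$ has bounded increments, so along a block it is at most $C\ell$ in absolute value. If $e_i=1$, it is at most $\Psi$, and
\[
T\,P\bigl(\Psi>\delta\,d_i(T)\bigr)\le C/(\delta^2\log T)\to0 .
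\]
This gives the second part of (H2), for any $\sigma_1,\sigma_2>0$.

The increments of $Y$ are stationary and integrable, and have mean zero by time reversal. By (B1), $Y_n/n\to0$ almost surely. Evaluating along the times $t_k$ gives $EX=0$.

We claim that for each $i$ and each $\eta>0$,
\begin{equation}\label{eq:maximal}
\lim_{\delta\to0}\limsup_{n\to\infty}P\Bigl(\max_{k\le\delta n}|W_k^{(i)}|>\eta\,d_i(n)\Bigr)=0 ,
\end{equation}
where the superscript denotes a coordinate. If $e_i=0$, this is Kolmogorov's inequality. If $e_i=1$, truncate the steps at $d=d_i(n)$. Lemma~\ref{lem:regen} gives
\[
nP(|X|>d)\to0,\qquad nE\bigl(|X|;|X|>d\bigr)=o(d),\qquad nE\bigl(|X|^2;|X|\le d\bigr)\le Cd^2 .
\]
Kolmogorov's inequality for the centered truncated steps then proves (\ref{eq:maximal}).

Let $k(n)$ be the index of the block in progress at time $n$. Then $k(n)/n\to1/\bar\ell$ almost surely. The difference $Y_n-W_{k(n)}$ is $Z_0$ plus a point of one of the first $n+1$ blocks. Combining the second part of (H2) with (\ref{eq:maximal}), we obtain
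\begin{equation}\label{eq:transfer}
\bigl(Y_n^{(i)}-W^{(i)}_{\lfloor n/\bar\ell\rfloor}\bigr)\big/d_i(n)\to0\qquad\mbox{in probability.}
\end{equation}
If $r=0$ or $r=2$, the first part of (H2) now follows from (B3).

\subsubsection{Parallel corridors}

Let $r=1$. By (B3) and (\ref{eq:transfer}), $W^{(1)}_{\lfloor n/\bar\ell\rfloor}/d_1(n)$ has a Gaussian limit with variance $\sigma_1^2>0$. The coordinate $X^{(2)}$ has all moments. So $W^{(2)}_{\lfloor n/\bar\ell\rfloor}/\sqrt n$ has a Gaussian limit with variance $\sigma_2^2=E(X^{(2)})^2/\bar\ell$.

Suppose that $\sigma_2=0$. Then all the $Z_k$ lie on one line, and so they occupy at most $N$ classes of $\Lat/N\Lat$. By (B1), applied to $N\Lat$, each such class is visited with frequency at most $N^{-2}$. The regeneration times have frequency $1/\bar\ell$, so $1/\bar\ell\le1/N$ for every $N$. This is impossible, and hence $\sigma_2>0$.

The two limits are independent. Indeed, $E|X^{(1)}X^{(2)}|<\infty$ by H\"older's inequality. With $u_i=\theta_i/d_i(n)$, the characteristic function of $X$ satisfies
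\[
|\phi(u_1,u_2)-\phi(u_1,0)-\phi(0,u_2)+1|\le|u_1u_2|\,E|X^{(1)}X^{(2)}|=o(1/n).
\]
Since $\phi(u_1,0)-1$ and $\phi(0,u_2)-1$ are $O(1/n)$, the limit of $\phi(u_1,u_2)^{\lfloor n/\bar\ell\rfloor}$ is the product of the two marginal limits.

This proves (H2) in all cases, and (\ref{eq:transfer}) gives the limit law of $A_n^{-1}Y_n$. Theorem~\ref{thm:lorentz} now follows from Theorem~\ref{thm:abstract}. \eop

\subsection{Proof of Theorem \ref{thm:time}}

Let $\tau_n$ be the time of the $n$th collision. The free flight is bounded, and it is continuous off a closed null set. It therefore lies between two Lipschitz functions whose means are as close as we wish. By (B5), $P(|\tau_n-n\bar\tau|>\delta n)\le Ce^{-cn}$ for each $\delta>0$.

Put $n_\pm=\lfloor(1\pm\delta)t/\bar\tau\rfloor$. With new constants depending on $\delta$, we have for every configuration
\[
S_{n_+}(\omega)-Ce^{-ct}\le S(t,\omega)\le S_{n_-}(\omega)+Ce^{-ct}.
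\]
The annealed and quenched asymptotics in Theorem~\ref{thm:lorentz} are subexponential, so the error terms are negligible. They are also negligible for the escape rates once $\gamma_N^+$ is small compared with $c$, and this has probability tending to one. Letting $\delta\to0$ and substituting $\Delta=2\bar\tau\mathcal D$ gives the three formulas. \eop

\subsection{Proof of Theorem \ref{thm:corridor}}

By Markov's inequality and the Borel--Cantelli lemma, $S_n(\omega)\le n^2\,\EE S_n$ for all large $n$, almost surely. This gives the first inequality.

For the last, let $Tv(T)=n$ and $v=v(T)$, as in (\ref{eq:v}). It suffices to prove that $S_n(\omega)\ge e^{-Cv}$ for large $n$. We use one long flight to reach exponentially many distant points.

Put $R=e^{4\beta v}$, and choose $L=O(\log R)$ with $P(t_0>L)\le R^{-4}$. By (B4), the probability that one of the first $L$ increments exceeds $R^2$ is $O(LR^{-4})$. Let $\mathcal I$ be the set of points $y_0+ky_1$ with $R/2\le k\le R$. For each $y\in\mathcal I$, (B4) gives
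\[
P(\kappa=y,\ t_0\le L,\ |Z_0|\le R^3)\ge cR^{-3}.
\]
There are $O(R^6)$ lattice points of norm at most $R^3$. So for large $n$ there is $z(y)\in\Lat$ with
\begin{equation}\label{eq:target}
P(\kappa=y,\ t_0\le L,\ Z_0=z(y))\ge R^{-10}.
\end{equation}

We do not know that the points $z(y)$ are distinct. To get around this, let $\mathcal Z$ consist of all the points $z(y)$ and $z(y)-y$. Then $\mathcal I\subset\mathcal Z-\mathcal Z$, so $\mathcal Z$ has at least $c\sqrt R$ elements.

Suppose that $z\in\mathcal Z$ and that $z+A_TD_1$ is empty. We claim that
\begin{equation}\label{eq:final}
S_n(\omega)\ge(1-\alpha)^LR^{-10}\,c\,e^{-(\Lambda+1)v}\ge e^{-Cv}.
\end{equation}
If $z=z(y)$, this follows from (\ref{eq:target}) and Lemma~\ref{lem:confine}. If $z=z(y)-y$, compute $S_n(\omega)$ with the process $(Y_{i+1}-\kappa)_{i\ge0}$, which has the law of $Y$. On the event in (\ref{eq:target}), this process is at $z$ at time $t_0-1$ and continues by independent blocks. The same bound results.

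Each ellipse $z+A_TD_1$, $z\in\mathcal Z$, meets $O(v)$ of the others. We can therefore select at least $c\sqrt R/v=ce^{2\beta v}/v$ disjoint ones. They are empty independently, each with probability $e^{-(\beta+o(1))v}$. The probability that none is empty is at most $\exp(-e^{(\beta-o(1))v})$, which is summable in $n$. Thus (\ref{eq:final}) holds almost surely for all large $n$. \eop

\begin{thebibliography}{99}\small

\bibitem{An} P. Antal, Enlargement of obstacles for the simple random walk, {\em Ann. Probab.} 23 (1995), 1061--1101.

\bibitem{BV} B. Ya. Balagurov and V. G. Vaks, Random walks of a particle on lattices with traps, {\em Sov. Phys. JETP} 38 (1974), 968--971.

\bibitem{BK} M. Biskup and W. K\"onig, Long-time tails in the parabolic Anderson model with bounded potential, {\em Ann. Probab.} 29 (2001), 636--682.

\bibitem{Bl} P. M. Bleher, Statistical properties of two-dimensional periodic Lorentz gas with infinite horizon, {\em J. Stat. Phys.} 66 (1992), 315--373.

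\bibitem{BLL} H. J. Brascamp, E. H. Lieb and J. M. Luttinger, A general rearrangement inequality for multiple integrals, {\em J. Funct. Anal.} 17 (1974), 227--237.

\bibitem{BS} L. A. Bunimovich and Ya. G. Sinai, Statistical properties of Lorentz gas with periodic configuration of scatterers, {\em Comm. Math. Phys.} 78 (1981), 479--497.

\bibitem{BSC} L. A. Bunimovich, Ya. G. Sinai and N. I. Chernov, Statistical properties of two-dimensional hyperbolic billiards, {\em Russian Math. Surveys} 46 (1991), 47--106.

\bibitem{Ch} N. Chernov, Decay of correlations and dispersing billiards, {\em J. Stat. Phys.} 94 (1999), 513--556.

\bibitem{CD} N. Chernov and D. Dolgopyat, Anomalous current in periodic Lorentz gases with infinite horizon, {\em Russian Math. Surveys} 64 (2009), 651--699.

\bibitem{CM} N. Chernov and R. Markarian, {\em Chaotic Billiards}, Amer. Math. Soc., 2006.

\bibitem{CGB} I. Claus, P. Gaspard and H. van Beijeren, Fractals and dynamical chaos in a random 2D Lorentz gas with sinks, {\em Physica D} 187 (2004); arXiv:nlin/0309051.

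\bibitem{DWY} M. Demers, P. Wright and L.-S. Young, Escape rates and physically relevant measures for billiards with small holes, {\em Comm. Math. Phys.} 294 (2010), 353--388.

\bibitem{DV1} M. D. Donsker and S. R. S. Varadhan, Asymptotics for the Wiener sausage, {\em Comm. Pure Appl. Math.} 28 (1975), 525--565.

\bibitem{DV2} M. D. Donsker and S. R. S. Varadhan, On the number of distinct sites visited by a random walk, {\em Comm. Pure Appl. Math.} 32 (1979), 721--747.

\bibitem{Fu} R. Fukushima, From the Lifshitz tail to the quenched survival asymptotics in the trapping problem, {\em Electron. Commun. Probab.} 14 (2009), 435--446.

\bibitem{Gr} G. Grimmett, {\em Percolation}, 2nd ed., Springer, 1999.

\bibitem{KP} K. Kaleta and K. Pietruska-Pa{\l}uba, The quenched asymptotics for nonlocal Schr\"odinger operators with Poissonian potentials, {\em Potential Anal.} 52 (2020), 161--202.

\bibitem{Ka} O. Kallenberg, {\em Foundations of Modern Probability}, 2nd ed., Springer, 2002.

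\bibitem{Ko} A. Korepanov, Equidistribution for nonuniformly expanding dynamical systems, and application to the almost sure invariance principle, {\em Comm. Math. Phys.} 359 (2018), 1123--1138.

\bibitem{La} S. P. Lalley, Regenerative representation for one-dimensional Gibbs states, {\em Ann. Probab.} 14 (1986), 1262--1271.

\bibitem{MN} I. Melbourne and M. Nicol, Large deviations for nonuniformly hyperbolic systems, {\em Trans. Amer. Math. Soc.} 360 (2008), 6661--6676.

\bibitem{MPT} I. Melbourne, F. P\`ene and D. Terhesiu, Local large deviations for periodic infinite horizon Lorentz gases, {\em J. Anal. Math.} 152 (2024); arXiv:2108.13748.

\bibitem{Pe} F. P\`ene, Asymptotic of the number of obstacles visited by the planar Lorentz process, {\em Discrete Contin. Dyn. Syst.} 24 (2009), 567--587.

\bibitem{PS} Y. Peres and P. Sousi, An isoperimetric inequality for the Wiener sausage, {\em Geom. Funct. Anal.} 22 (2012), 1000--1014.

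\bibitem{RY} L. Rey-Bellet and L.-S. Young, Large deviations in non-uniformly hyperbolic dynamical systems, {\em Ergodic Theory Dynam. Systems} 28 (2008), 587--612.

\bibitem{SZ} L. Saloff-Coste and T. Zheng, Large deviations for stable like random walks on $\mathbb Z^d$ with applications to random walks on wreath products, {\em Electron. J. Probab.} 18 (2013), no. 93.

\bibitem{Si} Ya. G. Sinai, Dynamical systems with elastic reflections, {\em Russian Math. Surveys} 25 (1970), 137--189.

\bibitem{SV} D. Sz\'asz and T. Varj\'u, Limit laws and recurrence for the planar Lorentz process with infinite horizon, {\em J. Stat. Phys.} 129 (2007), 59--80.

\bibitem{Sz} A.-S. Sznitman, {\em Brownian Motion, Obstacles and Random Media}, Springer, 1998.

\bibitem{Yo} L.-S. Young, Statistical properties of dynamical systems with some hyperbolicity, {\em Ann. of Math.} 147 (1998), 585--650.

\end{thebibliography}

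\end{document}
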